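\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{unnumberedtheorem}{Theorem}
\newtheorem*{unnumberedcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Seg}{\mathcal{S}\mathit{eg}}
\newcommand{\Cat}{\mathcal{C}\mathit{at}}
\newcommand{\Tr}{\mathcal{T}\!\mathit{r}}
\newcommand{\Top}{\mathcal{T}\!\mathit{op}}
\newcommand{\Set}{\mathcal{S}\mathit{et}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
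\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dPi}{\vec\Pi}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\title{A model with strict interchange for weak $\omega$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every weak $n$-category is equivalent to a Trimble $n$-category for the operad of nondecreasing reparameterizations, and hence to an algebraic one in which every interchange law is an equality. The construction is functorial and preserves finite products. It also applies to $(\infty,n)$-categories and to coinductively complete $(\infty,\infty)$-categories.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{strict $\omega$-category} is a globular set with composition operations that obey three families of equations: associativity, unitality and interchange. Its homotopy theory can be read off from its cells through the coinductive notion of \emph{$\omega$-equivalence}, for which Hadzihasanovic, Loubaton, Ozornova and Rovelli \cite{HLOR} established an explicit coherent classifying object. The higher categories met in practice, such as those of cobordisms, spans or bimodules, are instead weak. They are usually presented as diagrams of spaces subject to Segal conditions \cite{Rezk,BSP}, in which composites are only determined up to homotopy.

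One would like to present a weak higher category in the same terms as a strict one: by sets of cells and specified operations, with equivalences defined by coinduction, and with as many of the equations as possible. From dimension $3$ on they cannot all be kept, because unitality and interchange together force every braiding to be trivial (cf.~\cite{Simpson}). Several partial answers are available.
\begin{itemize}[leftmargin=*, label={>>}]
\item In dimension $3$, one can keep associativity and unitality and give up interchange \cite{GPS}.
\item Interchange can be kept in degenerate situations. For braided monoidal categories this was shown in two different ways by Joyal--Kock \cite{JK} and Cheng--Corner \cite{CC}, and for $E_n$-spaces it follows from Dunn's additivity theorem \cite{Dunn}.
\item For higher groupoids there is Henry's semistrict model \cite{Henry}, and a proof of Grothendieck's homotopy hypothesis is given in the preprint \cite{OAI}.
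\item In arbitrary dimension, Paoli \cite{Paoli} keeps all the equations at the cost of weakening globularity. Chanavat and Hadzihasanovic \cite{CH} semistrictify their diagrammatic model, whose relation to the standard models is the subject of conjectures in \cite{Chanavat}.
\end{itemize}

The classical globular definition with strict interchange is due to Trimble (see \cite[Definition Tr]{Leinster}), with variants by May \cite{May} and Cheng \cite{Cheng}. An $(n+1)$-category is defined to be enriched in $n$-categories and \emph{strict} functors, with composition parameterized by an operad of reparameterizations of the interval. Throughout, we use the operad of nondecreasing reparameterizations. It receives a map from the little intervals operad, so our models restrict to models for that choice as well.

Whether definitions of this kind capture all weak $n$-categories is part of the comparison problem raised in \cite{Leinster}. To our knowledge it has been open for every $n\geq3$. Write $\Tr_n$ for the category of Trimble $n$-categories, and $\Cat_n$ for the $\infty$-category of weak $n$-categories in the sense of Rezk. The limit $\Cat_\omega$ of the latter along truncation contains the $(\infty,d)$-categories for every $d$. There is a comparison functor $U_n\colon\Tr_n\to\Cat_n$, and we prove the following as Theorem \ref{main} and Corollary \ref{section}.

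\begin{unnumberedtheorem}
Let $0\leq n\leq\omega$. Every weak $n$-category is equivalent to one that underlies a Trimble $n$-category. More precisely, $U_n\colon\Tr_n\to\Cat_n$ admits a section once the weak equivalences of $\Tr_n$ are inverted.
\end{unnumberedtheorem}

All of these sections come from a single product-preserving functor $\dPi$, which assigns a \emph{fundamental $\omega$-category} to a Segal $\Theta$-space. The truncations of an $(\infty,\infty)$-category do not determine it in general, and $\dPi$ retains more than they do. The weak counterpart of the homotopy theory studied in \cite{HLOR} is that of coinductively complete $(\infty,\infty)$-categories (cf.~\cite{ORW}), which we treat in Theorem \ref{coinductive}.

\begin{unnumberedtheorem}
A coinductively complete $(\infty,\infty)$-category $X$ is determined by $\dPi X$. Its maximal sub-$(\infty,d)$-category underlies the Trimble $\omega$-category obtained from $\dPi X$ by keeping only $\omega$-equivalences above dimension $d$.
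\end{unnumberedtheorem}

As $\dPi$ preserves products, composition along objects can moreover be made entirely strict (Corollary \ref{enriched}). For $n=2$, this removes the degeneracy assumption from the result of Cheng and Corner.

\begin{unnumberedcorollary}
Every weak $(n+1)$-category is equivalent to a category strictly enriched in the cartesian category $\Tr_n$.
\end{unnumberedcorollary}

The proof replaces the arrows of a Segal space by \emph{directed paths} in its realization. A point of the realization is an interval with finitely many labelled points, and along a directed path these points all move the same way. Directed paths can be concatenated and reparameterized on the nose. Describing the realization as a filtered colimit, following Drinfeld \cite{Drinfeld}, makes the construction preserve products strictly, and this is what allows us to iterate it. The main technical point, Proposition \ref{edge}, is that directed paths recover the original mapping spaces. It is a directed form of Segal's scanning argument \cite{Segal}, and is close in spirit to \cite{DS,Ziemianski}.

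Two questions are not settled here. We do not prove that $U_n$ becomes an equivalence after localization, but only that $\Cat_n$ is a retract of the localization. Also, Trimble's own operad allows reparameterizations that backtrack, and these do not act on our models.

\section{Higher categories with strict interchange}

\subsection{Weak $n$-categories}

Let $\Theta$ be Joyal's cell category, with objects written $[m](\theta_1,\dots,\theta_m)$. We denote by $\Seg$ the $\infty$-category of presheaves of spaces on $\Theta$ that satisfy the Segal conditions of \cite{Rezk}. No completeness is imposed. We use the following notation and standard facts \cite{Rezk,GH,HaugsengRect,HaugsengTheta}.
\begin{itemize}[leftmargin=*, label={>>}]
\item Given $X\in\Seg$, its \emph{space of objects} is $X_0\coloneqq X([0])$. For each $\theta$, the formula $X^\theta_m\coloneqq X([m](\theta,\dots,\theta))$ defines a Segal space with $X^\theta_0=X_0$. As $\theta$ varies, the fibers of $X_1^\theta\to X_0\times X_0$ form the \emph{homs} $X(x,y)\in\Seg$.
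\item Given a set $S$, the category $\Delta_S$ has as objects the sequences $\bx=(x_0,\dots,x_m)$ in $S$. Its maps $\by\to\bx$ are the maps $\alpha$ of $\Delta$ with $y_i=x_{\alpha(i)}$. A \emph{precategory} on $S$ is a functor $A\colon\Delta_S^\op\to\Seg$ whose Segal maps $A(\bx)\to\prod_iA(x_{i-1},x_i)$ are equivalences.
\item Taking fibers of $X_m^\theta\to X_0^{m+1}$ identifies the objects $X\in\Seg$ for which $X_0$ is a set with the precategories. For arbitrary $X$ and $S\to X_0$, these fibers define a precategory $X|_S$. It comes with a natural map $X|_S\to X$ that is an equivalence on homs.
\item A \emph{weak $0$-category} is a constant presheaf on a set. A \emph{weak $(n+1)$-category} is an $X\in\Seg$ whose homs are weak $n$-categories and for which $X^{[0]}$ is complete. Weak $n$-categories span a full subcategory $\Cat_n\subseteq\Seg$.
\end{itemize}

We say that $X\to Y$ is \emph{$0$-surjective} if $\pi_0X_0\to\pi_0Y_0$ is surjective. The next statement collects what we need from the theory of completion in \cite[\textsection5, \textsection6.1]{GH}.

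\begin{prop}\label{truncation}
The inclusion $\Cat_n\subseteq\Seg$ has a left adjoint $h_n$, which preserves finite products.
\begin{enumerate}[leftmargin=*]
\item The set $h_0X$ is the quotient of $\pi_0X_0$ that identifies $x$ with $y$ whenever $X(x,y)$ is nonempty.
\item The unit $X\to h_{n+1}X$ is $0$-surjective, and on homs it is the unit of $h_n$.
\item A $0$-surjective map that is an $h_n$-equivalence on homs is an $h_{n+1}$-equivalence.
\end{enumerate}
\end{prop}

We let $\Cat_\omega$ be the limit of the $\Cat_n$ along the functors $h_n$. Any $(\infty,d)$-category $X$ satisfies $X\simeq\lim_nh_nX$ (see \cite{GepnerHeine}), so we may regard it as an object of $\Cat_\omega$. The following lemma is a form of results in \cite{ORW,GepnerHeine}.

\begin{lem}\label{towers}
Let $(C_n)_n\in\Cat_\omega$, and let $X\coloneqq\lim_nC_n$ in $\Seg$. Then each map $h_nX\to C_n$ is an equivalence.
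\end{lem}

\begin{proof}
Call a map \emph{$(k+1)$-surjective} if it is $0$-surjective, and $k$-surjective on homs. By Proposition \ref{truncation} and induction, the unit of $h_k$ is $k$-surjective, and $(k+1)$-surjective maps are $h_k$-equivalences. Since homs commute with limits, another induction shows that the projections from the limit of a tower of $k$-surjective maps are $k$-surjective. Thus $X\to C_{n+1}$ is $(n+1)$-surjective, and $h_nX\simeq h_nC_{n+1}\simeq C_n$.
\end{proof}

\subsection{Trimble $n$-categories}

We follow \cite{Cheng,CL}. Let $\Top$ be the category of compactly generated spaces.

\begin{notn}
For $k\geq0$, let $E(k)$ be the space of nondecreasing continuous surjections $[0,1]\to[0,k]$. These convex spaces form a nonsymmetric operad, in which $e\circ(e_1,\dots,e_k)$ is $e$ followed by the juxtaposition of $e_1,\dots,e_k$.
\end{notn}

\begin{defn}
Let $\cV$ be a category with finite products, and let $j\colon\Top\to\cV$ preserve them. An \emph{$E$-category in $\cV$} consists of a set of objects, homs $A(x,y)\in\cV$, and composition maps
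\[
jE(k)\times A(x_0,x_1)\times\dots\times A(x_{k-1},x_k)\to A(x_0,x_k),\qquad k\geq0,
\]
compatible with the composition and the unit of $E$. With the strictly structure-preserving functors as morphisms, these form a category with finite products.
\end{defn}

For instance, the points and the path spaces $K(x,y)$ of a space $K$ form an $E$-category in $\Top$.

\begin{const}\label{trimble}
Let $\Tr_0\coloneqq\Set$ and $\Pi_0\coloneqq\pi_0$. Given $\Tr_n$ and a product-preserving functor $\Pi_n\colon\Top\to\Tr_n$, let $\Tr_{n+1}$ be the category of $E$-categories in $\Tr_n$. Let $\Pi_{n+1}K$ be obtained by applying $\Pi_n$ to the path spaces of $K$. The objects of $\Tr_n$ are the \emph{Trimble $n$-categories}.

Starting from the underlying set functor in place of $\pi_0$, the same recursion yields categories $\Tr'_n$ and functors $\Pi'_n$. Forgetting the top cells arranges these in a tower. Its limit is the category $\Tr_\omega$ of \emph{Trimble $\omega$-categories}, which comes with a functor $\Pi_\omega\colon\Top\to\Tr_\omega$. A Trimble $\omega$-category is the same thing as an $E$-category in $\Tr_\omega$.

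For $n<m\leq\omega$ there is a product-preserving \emph{truncation} $\tau_n\colon\Tr_m\to\Tr_n$ with $\tau_n\Pi_m=\Pi_n$. Here $\tau_0A$ is the set of objects of $A$ modulo zigzags of $1$-cells, and $\tau_{n+1}$ applies $\tau_n$ to homs.
\end{const}

\begin{rmk}\label{interchange}
A point $e\in E(2)$ provides binary compositions $*_i$ in every Trimble $n$-category, and the point $E(0)$ provides identities. Each $*_i$ is a strict functor between iterated homs. So, for $i<l$, we have equalities
\[
(a*_lb)*_i(c*_ld)=(a*_ic)*_l(b*_id)\quad\text{ and }\quad\id_{a*_ib}=\id_a*_i\id_b.
\]
\end{rmk}

\subsection{The homotopy theory of Trimble $n$-categories}

Let $S$ be a set. For a map $\alpha\colon(y_0,\dots,y_l)\to(x_0,\dots,x_m)$ of $\Delta_S$, let $T(\alpha)$ be the space of nondecreasing continuous maps $[0,l]\to[0,m]$ that extend $\alpha$. We have $T(\alpha)\cong\prod_iE(\alpha(i)-\alpha(i-1))$. These contractible spaces are the components of the mapping spaces of a topological category $T_S$, so $T_S\to\Delta_S$ is an equivalence of $\infty$-categories.

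A \emph{$T_S$-diagram} in $\cV$ consists of objects $A(\bx)$ and maps $jT(\alpha)\times A(\bx)\to A(\by)$ that respect composition and identities. An $E$-category with set of objects $S$ is precisely a $T_S$-diagram in which the inclusions of the unit intervals induce isomorphisms $A(\bx)\cong\prod_iA(x_{i-1},x_i)$.

\begin{const}\label{descent}
Let $\cD_S$ be the category of pairs $([p],\bx)$ with $[p]\in\Delta$ and $\bx\in\Delta_S$. A map $([p],\bx)\to([q],\by)$ consists of a map $[p]\to[q]$ and a continuous map $|\Delta^p|\to T_S(\by,\bx)$. Any $T_S$-diagram $A$ defines a functor
\[
\cD_S\to\cV,\qquad([p],\bx)\mapsto j|\Delta^p|\times A(\bx).
\]
The projection $\cD_S\to\Delta$ is the fibration classified by the simplicial category $\Sing T_S^\op$. By \cite[Corollary 3.3.4.3]{HTT}, its localization at the cartesian maps is the colimit of this simplicial diagram of categories, which is $T_S^\op\simeq\Delta_S^\op$.

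Now let $u\colon\cV\to\cC$ be a product-preserving functor to an $\infty$-category, such that every $uj|\Delta^p|$ is terminal. The composite $\cD_S\to\cC$ inverts the cartesian maps, so it factors uniquely through a functor
\[
u_!A\colon\Delta_S^\op\to\cC,\qquad\bx\mapsto uA(\bx).
\]
This is natural in $(S,A)$ and in $u$. If $\cC=\Seg$, it sends $E$-categories to precategories and preserves finite products.
\end{const}

\begin{const}
We define product-preserving functors $U_n\colon\Tr_n\to\Cat_n$ such that $U_n\Pi_nK$ is terminal for every contractible space $K$. We let $U_0$ be the identity, and set
\[
U_{n+1}A\coloneqq h_{n+1}\big((U_n)_!A\big).
\]
The path spaces of a contractible space are contractible, so the condition on $U_{n+1}\Pi_{n+1}$ follows from Proposition \ref{truncation}(3).

There are natural $h_n$-equivalences $t_n\colon U_{n+1}A\to U_n\tau_nA$. For $n=0$ this is Proposition \ref{truncation}(1), and $t_{n+1}$ is induced by $(t_n)_!$, using Proposition \ref{truncation}(3). Hence the functors $U_n\tau_n$ assemble into $U_\omega\colon\Tr_\omega\to\Cat_\omega$. For $n\leq\omega$, we say that $U_nA$ \emph{underlies} $A$, and we call the maps inverted by $U_n$ \emph{weak equivalences}.
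\end{const}

Let $\Seg^{\mathrm{top}}$ be the ordinary category of functors $\Theta^\op\to\Top$ that represent objects of $\Seg$. Its localization at the levelwise weak equivalences is $\Seg$. We can now state the main result, whose proof is completed in Section \ref{fundamental}.

\begin{thm}\label{main}
There is a functor $\dPi\colon\Seg^{\mathrm{top}}\to\Tr_\omega$ that preserves finite products, together with natural equivalences
\[
h_nX\simeq U_n\tau_n\dPi X,\qquad 0\leq n<\omega,
\]
that are compatible with truncation.
\end{thm}

\section{The directed path model for a Segal space}

\subsection{Quasi-spaces}

To avoid topologizing spaces of directed paths, we use a variant of Spanier's quasi-topologies \cite{Spanier}.

\begin{defn}
A \emph{quasi-space} is a presheaf of sets $X$ on the category of compact polyhedra and all continuous maps, such that $X(\varnothing)$ is a point and
\[
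X(K\cup L)\cong X(K)\times_{X(K\cap L)}X(L)
\]
for all closed subpolyhedra $K,L$ of a compact polyhedron. We refer to this property as \emph{gluing}.
\end{defn}

Quasi-spaces are closed under limits, and every space defines one. We set $\Sing_pX\coloneqq X(|\Delta^p|)$. Let $Z$ be a polyhedron, possibly noncompact, with a locally finite ordered triangulation $Q$. By gluing, maps $Z\to X$ correspond to simplicial maps $Q\to\Sing X$. In particular $\Sing X$ is a Kan complex, because a simplex retracts onto each horn. All homotopical notions for quasi-spaces and their diagrams, such as weak equivalences, Reedy fibrations and Segal conditions, are defined by applying $\Sing$.

\begin{lem}\label{replacement}
There is an endofunctor $R$ of simplicial quasi-spaces that preserves finite products and takes Reedy fibrant values, with a natural levelwise weak equivalence $X\to RX$.
\end{lem}

\begin{proof}
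The formula $Y^{\Delta^p}\coloneqq Y(-\times|\Delta^p|)$ extends by limits to a cotensor of quasi-spaces by simplicial sets. By gluing, $\Sing$ preserves this cotensor. So we can form Bousfield--Kan homotopy limits of quasi-spaces, and they commute with $\Sing$ and with products.

For a simplicial set $A$, let $RX(A)$ be the homotopy limit of $X_l$ over the simplices $\Delta^l\to A$. As a functor of $A$, this sends colimits to limits and monomorphisms to fibrations. Thus $RX_m\coloneqq RX(\Delta^m)$ is Reedy fibrant. The map $X_m\to RX_m$ is a weak equivalence because $\Delta^m$ has a terminal simplex.
\end{proof}

\subsection{The covariant homotopy theory of simplicial quasi-spaces}

A map of simplicial spaces $Y\to X$ is a \emph{left fibration} if the maps $Y_m\to Y_0\times^h_{X_0}X_m$ given by the first vertex are equivalences. A map is \emph{initial} if it is left orthogonal to all left fibrations in the $\infty$-category of simplicial spaces.

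Initial maps are closed under composition, cobase change, retracts and colimits of arrows. If $f$ and $gf$ are initial, so is $g$. The pushout-product of $\{0\}\to\Delta^1$ with any map is initial (see e.g.~\cite[\textsection4]{Martini}). It follows that an inclusion $A\subseteq B$ is initial if there is a homotopy $\Delta^1\times B\to B$, constant on $A$, from a retraction onto $A$ to the identity. Indeed, such an inclusion is a retract of its own pushout-product with $\{0\}\to\Delta^1$.

A \emph{simplicial polyhedron} is a simplicial object in polyhedra and piecewise linear maps. We regard a polyhedron as a constant simplicial one.

\begin{lem}\label{lifts}
Let $p\colon Y\to X$ be a Reedy fibration of simplicial quasi-spaces that is a left fibration. For a simplicial polyhedron $Z$ over $X$, let $\Gamma(Z)$ be the simplicial set whose $r$-simplices are the maps $Z\times|\Delta^r|\to Y$ over $X$.
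\begin{enumerate}[leftmargin=*]
\item If $Z'\subseteq Z$ is levelwise a closed subpolyhedron, then $\Gamma(Z)\to\Gamma(Z')$ is a Kan fibration.
\item If $Z'\to Z$ is initial, then $\Gamma(Z)\to\Gamma(Z')$ is a weak equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), let $L_m\subseteq Z_m$ be the union of $Z'_m$ with the images of the degeneracies, all of which are closed subpolyhedra. By gluing, extending a lift from simplicial degrees below $m$ to degree $m$ amounts to lifting $L_m\subseteq Z_m$ against the $m$-th relative matching map of $p$. After triangulating the pair $(Z_m,L_m)$, this is a lifting problem for a monomorphism of simplicial sets against a Kan fibration. So $\Gamma(Z)\to\Gamma(Z')$ is the limit of a tower of Kan fibrations.

Take $Z'=\varnothing$, and compare this tower with the analogous one for lifts of $\Sing Z\to\Sing X$ along $\Sing p$. A triangulation of a polyhedron is weakly equivalent to its singular complex. Also, for finitely many closed subpolyhedra, the union of their singular complexes is weakly equivalent to the singular complex of their union. So the comparison is a weak equivalence on the fibers at each stage, and hence in the limit. Thus $\Gamma(Z)$ computes the derived space of lifts, naturally in $Z$, and (2) follows from the definition of initial maps.
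\end{proof}

\begin{const}
Let $B$ be a compact polyhedron, and $F$ a finite set of continuous functions $B\to[0,1]$. We define a simplicial polyhedron $Z_F(B)$ by
\[
Z_F(B)_m\coloneqq\{(b,s_0,\dots,s_m)\mid 0<s_0\leq\dots\leq s_m<1,\ s_i\neq f(b)\text{ for all }i\text{ and }f\in F\},
\]
where faces and degeneracies omit and repeat the $s_i$. For a closed subpolyhedron $B'\subseteq B$, we write $Z_F(B')$ for the part over $B'$. When $B=K\times[0,m]$, we say that $F$ is \emph{directed} if each $f(k,t)$ is nonincreasing in $t$.
\end{const}

The next lemma is where directedness matters.

\begin{lem}\label{initial}
\leavevmode
\begin{enumerate}[leftmargin=*]
\item The projection $Z_F(B)\to B$ is initial.
\item If $F$ is directed, the inclusion $Z_F(K\times\{0\})\to Z_F(K\times[0,1])$ is initial.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\subseteq B\times(0,1)$ be upward closed in the second variable, and let $Z_W\subseteq Z_F(B)$ consist of the simplices with all vertices in $W$. Membership only depends on the first vertex, so $W\mapsto Z_W$ preserves unions and intersections. Suppose that a family of open sets of this kind is closed under binary intersections and covers $Z_F(B)_0$. Then $Z_F(B)$ is the homotopy colimit of the $Z_W$, by \cite[Theorem A.3.1]{HA} applied in each degree.

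Call $W=V\times(a,1)$ a \emph{box} if $a>0$ and, for some $a'\in(a,1)$, no $f\in F$ takes a value in $[a,a']$ on $V$. In this case, the section $V\to Z_W$ given by $s=a'$ is initial. Indeed, the homotopy $s\mapsto\max(s,(1-\lambda)a+\lambda a')$ deforms $Z_W$ levelwise onto the part where $s\geq a'$. There the section is the least element of each fiber, which provides the required $\Delta^1$-homotopy. By cancellation, we obtain two consequences:
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item the projection $Z_W\to V$ is initial;
\item if $V'\subseteq V$ is a homotopy equivalence, then $Z_{V'\times(a,1)}\to Z_{V\times(a,1)}$ is initial.
\end{enumerate}

Open boxes are closed under binary intersections and cover $Z_F(B)_0$. By the same theorem of \cite{HA}, their bases $V$ have homotopy colimit $B$. So (1) follows from (a) by passing to the colimit.

For (2), consider an open set $V\subseteq K$ and numbers
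\[
0=t_0<\dots<t_r=1,\qquad 0<a_1\leq\dots\leq a_r<1,
\]
such that no $f\in F$ takes the value $a_i$ on $\overline V\times[t_{i-1},t_i]$. Put $J_i\coloneqq[0,t_i)$ for $i<r$, and $J_r\coloneqq[0,1]$. We call the open set
\[
W=\bigcup_{i=1}^rV\times J_i\times(a_i,1)
\]
a \emph{staircase}. The intersection of two staircases is a staircase: pass to a common subdivision, and take the larger level on each step.

We claim that every point $(k,t,s)$ lies in a staircase. Choose $a_1\in(0,s)$ different from all the values $f(k,0)$. Suppose that $t_{i-1}$ and $a_i<s$ have been chosen, with $a_i$ different from all the $f(k,t_{i-1})$. If no $f(k,-)$ takes the value $a_i$ on $[t_{i-1},1]$, we stop. Otherwise, let $t'>t_{i-1}$ be the first time at which one of them, say $f$, does. Choose $t_i\in(t_{i-1},t')$ with $f(k,t_i)<s$. Then choose $a_{i+1}\in(f(k,t_i),s)$ different from the values of all members of $F$ at $(k,t_i)$.

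By directedness, $a_{i+1}>a_i$, and a function that lies below the current level stays below it. Moreover $f$ has passed from above the level to below it. So the process stops after at most $|F|$ jumps. By compactness, a sufficiently small neighborhood $V$ of $k$ completes these data to a staircase. All its levels are below $s$, which proves the claim.

It now suffices to show that $Z_{W\cap\{t=0\}}\to Z_W$ is initial for each staircase $W$. By compactness, there is $\delta>0$ with $\delta<t_1$ and $a_r+\delta<1$, such that no $f\in F$ takes a value in $[a_i,a_i+\delta]$ when $k\in V$ and $t_{i-1}-\delta\leq t\leq t_i$. Let $W_i$ be the union of the first $i$ terms of $W$. The map $Z_{W\cap\{t=0\}}\to Z_{W_1}$ is initial by (b). For $i>1$, the set $W_i$ is the union of $W_{i-1}$ with the open box
\[
V\times\big(J_i\cap(t_{i-1}-\delta,1]\big)\times(a_i,1),
\]
and these two sets meet in $V\times(t_{i-1}-\delta,t_{i-1})\times(a_i,1)$. So $Z_{W_{i-1}}\to Z_{W_i}$ is a homotopy cobase change of a map as in (b), and is therefore initial.
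\end{proof}

\subsection{The directed path model for a Segal space}

In this subsection, $X$ is a simplicial quasi-space, and $S$ is a set with a map to the set of points of $X_0$.

\begin{const}
Let $\bx=(x_0,\dots,x_m)\in\Delta_S$, and let $K$ be a compact polyhedron. We define
\[
PX(\bx)(K)\subseteq\colim_{F\text{ directed}}\Hom\big(Z_F(K\times[0,m]),X\big)
\]
to be the set of classes that have a representative whose restriction to $Z_F(K\times\{i\})$ is constant at $x_i$, for each integer $0\leq i\leq m$. The colimit is filtered, with transition maps given by restriction as $F$ grows.
\end{const}

\begin{lem}\label{paths}
The $PX(\bx)$ are quasi-spaces, and they form an $E$-category $PX$ with set of objects $S$. The functor $(X,S)\mapsto PX$ preserves finite products.
\end{lem}

\begin{proof}
Directed sets of functions are stable under pullback along continuous maps $K'\to K$. They are also stable under pullback along the map $K\times[0,l]\to K\times[0,m]$ defined by a continuous family $K\to T(\alpha)$. So $PX$ is a $T_S$-diagram of presheaves.

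Let $K'\subseteq K$ be a closed subpolyhedron. A function on $K'\times[0,m]$ that is nonincreasing in $t$ extends to such a function on $K\times[0,m]$: take a Tietze extension $f$, and replace it by $\min_{t'\leq t}f(k,t')$. Functions on $K\times[i-1,i]$ or on $K\times\{i\}$ extend as well, by retracting $[0,m]$ monotonically onto the smaller set.

Hence any finite collection of classes defined on such pieces, and of equalities between them, can be represented using a single $F$ on $K\times[0,m]$. For fixed $F$, maps out of $Z_F$ glue along closed subpolyhedra of the base. This proves both the gluing property of $PX(\bx)$ and the isomorphism $PX(\bx)\cong\prod_iPX(x_{i-1},x_i)$. The last assertion holds because filtered colimits commute with finite products.
\end{proof}

We write $X(\bx)$ for the fiber of $X_m\to X_0^{m+1}$ over $\bx$, and we fix the function $g(t)\coloneqq\min(1,2-2t)$. There is a map $Z_{\{g\}}(K\times[0,1])\to K\times\Delta^1$ that sends the vertex $(k,t,s)$ to $(k,0)$ if $s<g(t)$, and to $(k,1)$ if $s>g(t)$. Precomposing with it defines
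\[
\varepsilon\colon X(x,y)\to PX(x,y).
\]

\begin{prop}\label{edge}
If $X$ is Reedy fibrant and satisfies the Segal condition, then $\varepsilon$ is a weak equivalence.
\end{prop}

\begin{proof}
Let $Y$ be the slice of $X$ under $x$, so that $Y_m$ is the fiber over $x$ of the first vertex map $X_{m+1}\to X_0$. The projection $p\colon Y\to X$ is a left fibration by the Segal condition. It is a Reedy fibration because its relative matching maps are base changes of the matching maps of $X$.

Let $\widetilde P(K)$ be the set of pairs $(u,\gamma)$, where $u\in X(x,y)(K)\subseteq Y_0(K)$ and
\[
\gamma\in\colim_{F\text{ directed}}\Hom\big(Z_F(K\times[0,1]),Y\big)
\]
has a representative that is constant at $\id_x$ over $K\times\{0\}$ and is pulled back from $u$ over $K\times\{1\}$. As in Lemma \ref{paths}, this defines a quasi-space. It has projections
\[
X(x,y)\xleftarrow{\ q\ }\widetilde P\xrightarrow{\ \pi\ }PX(x,y).
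\]

We first show that $\pi$ is a trivial fibration. Let $K'\subseteq K$ be a closed subpolyhedron, and take an element of $PX(x,y)(K)$ with a lift over $K'$. Represent all the data using a single directed $F$, and use the notation of Lemma \ref{lifts}. For $L\in\{K',K\}$, let $G(L)$ be the fiber of
\[
\Gamma(Z_F(L\times[0,1]))\to\Gamma(Z_F(L\times\{0\}))
\]
over the constant lift $\id_x$. By Lemmas \ref{lifts} and \ref{initial}(2), it is contractible, and it maps to $\Gamma(Z_F(L\times\{1\}))$ by a Kan fibration.

Regard $L$ as lying over $y$, so that the vertices of $\Gamma(L)$ are the elements of $X(x,y)(L)$. By Lemmas \ref{lifts} and \ref{initial}(1), the map $\Gamma(L)\to\Gamma(Z_F(L\times\{1\}))$ is a weak equivalence. Hence
\[
\Lambda(L)\coloneqq G(L)\times_{\Gamma(Z_F(L\times\{1\}))}\Gamma(L)
\]
is contractible. Both maps in
\[
\Lambda(K)\to\Lambda(K')\times_{\Gamma(K')}\Gamma(K)\to\Lambda(K')
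\]
are Kan fibrations by Lemma \ref{lifts}(1), the first being a base change of the restriction to $Z_F(K'\times[0,1]\cup K\times\{0,1\})$. So the composite is surjective on vertices, and the given lift extends over $K$.

Next we show that $q$ is a homotopy equivalence. Given $\gamma\colon Z_F(B)\to Y$ and a continuous function $v\colon B\to[0,1]$, we define $\gamma^v\colon Z_{F\cup\{v\}}(B)\to Y$ by replacing the value at each vertex $(b,s)$ with $s<v(b)$ by $\id_x$. Explicitly, consider the open and closed set of $m$-simplices with exactly $i$ vertices below $v$. On it, we compose $\gamma$ with the operator on $Y_m\subseteq X_{m+1}$ induced by the endomorphism of $[m+1]$ that sends $0,\dots,i$ to $0$ and fixes the other elements. These maps commute with faces and degeneracies.

Let $\bar u$ be the pullback of $u\in X(x,y)(K)$ to $Z_\varnothing(K\times[0,1])$. Then $\sigma(u)\coloneqq(u,\bar u^g)$ defines a section of $q$, and $\pi\sigma=\varepsilon$. For a continuous map $\lambda\colon K\to[0,1]$, put
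\[
r_\lambda(k,t)\coloneqq\big(k,\min(1,(1+\lambda(k))t)\big),\qquad H\big((u,\gamma),\lambda\big)\coloneqq\big(u,(r_\lambda^*\gamma)^{\lambda g}\big).
\]
Directedness is preserved, since $r_\lambda$ is nondecreasing and $\lambda g$ is nonincreasing in $t$. The condition over $K\times\{0\}$ still holds, and so does the one over $K\times\{1\}$ because $g(1)=0$. Thus $H$ is a map $\widetilde P\times[0,1]\to\widetilde P$.

At $\lambda=0$ this map is the identity. At $\lambda=1$ its value is constant at $\id_x$ over $K\times[0,\frac12]$, where $g=1$. It agrees with $\bar u^g$ over $K\times[\frac12,1]$, where $r_1^*\gamma=\bar u$. By gluing, this value is $\sigma(u)$. So $\sigma$ is a homotopy equivalence, and $\varepsilon=\pi\sigma$ is a weak equivalence.
\end{proof}

It remains to compare the compositions.

\begin{prop}\label{comparison}
If $X$ is Reedy fibrant and satisfies the Segal condition, then the $T_S$-diagrams $\by\mapsto\Sing X(\by)$ and $\by\mapsto\Sing PX(\by)$ are connected by a zigzag of weak equivalences, naturally in $(X,S)$. Here $T_S$ acts on the first diagram through $\Delta_S$.
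\end{prop}

\begin{proof}
Let $\bx=(x_0,\dots,x_l)$ and $\by=(y_0,\dots,y_m)$. Let $N(\bx,\by)$ be the space of tuples $f_1\leq\dots\leq f_l$ of nonincreasing continuous functions $[0,m]\to[0,1]$ that take values in $\{0,1\}$ at the integers, and for which $\alpha(i)\coloneqq\#\{r\mid f_r(i)=0\}$ defines a map $\by\to\bx$ in $\Delta_S$. The fibers of $N(\bx,\by)\to\Delta_S(\by,\bx)$ are nonempty and convex.

The space $N(\bx,\by)$ is contravariant in $\by\in T_S$ by precomposition. It is covariant in $\bx\in\Delta_S$. Namely, put $f_0=0$ and $f_{l+1}=1$, and let a map $\beta$ send $(f_r)$ to the tuple whose $r'$-th entry is $f_r$, where $r$ is the least index with $\beta(r)\geq r'$, or $l+1$ if there is none.

A continuous family $K\to N(\bx,\by)$ determines a map
\[
Z_{\{f_1,\dots,f_l\}}(K\times[0,m])\to K\times\Delta^l,\qquad(k,t,s)\mapsto\big(k,\#\{r\geq1\mid f_r(k,t)<s\}\big),
\]
and acting by $\beta$ on the family amounts to postcomposing this map with $\beta$. We obtain maps $X(\bx)\times N(\bx,\by)\to PX(\by)$, dinatural in $\bx$ and natural in $\by$.

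Let $C(\by)$ be the two-sided bar construction over $\Delta_S$ of $\Sing X(-)$ and $\Sing N(-,\by)$. We then have natural maps of $T_S$-diagrams
\[
\Sing X(\by)\longleftarrow C(\by)\longrightarrow\Sing PX(\by).
\]
The left one is a weak equivalence, since $N(-,\by)$ is weakly equivalent to the corepresentable functor $\Delta_S(\by,-)$. For $m=1$ it has the section $u\mapsto(u,g)$, whose composite with the right one is $\varepsilon$. So the right one is a weak equivalence for $m=1$, by Proposition \ref{edge}. The same follows for all $m$, because all three diagrams satisfy the Segal condition.
\end{proof}

\section{The model with strict interchange for a weak $\omega$-category}\label{fundamental}

\subsection{The fundamental $\omega$-category}

Let $\cM$ be the category of presheaves of quasi-spaces on $\Theta$ that satisfy the Segal conditions up to homotopy. There are product-preserving functors $\Seg^{\mathrm{top}}\to\cM$ and $\Sing\colon\cM\to\Seg$, and constant diagrams give a product-preserving functor $c\colon\Top\to\cM$. We define $\dPi$ on all of $\cM$.

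\begin{const}
Given $X\in\cM$, let $S$ be the set of points of $X_0$. With $R$ as in Lemma \ref{replacement}, we set
\[
\cP X(x,y)(\theta)\coloneqq P(RX^\theta)(x,y),\qquad x,y\in S,\quad\theta\in\Theta.
\]
\end{const}

\begin{prop}\label{unfold}
This defines a product-preserving functor $\cP$ from $\cM$ to $E$-categories in $\cM$. There is a natural equivalence of precategories
\[
\Sing_!\cP X\simeq(\Sing X)|_S.
\]
For a space $K$, there are natural maps $c(K(x,y))\to\cP(cK)(x,y)$ that form a functor of $E$-categories.
\end{prop}

\begin{proof}
Since $RX^\theta$ is Reedy fibrant, $(RX^\theta)(\bx)$ computes the homotopy fiber of $X^\theta_m\to X_0^{m+1}$ over $\bx$. Applying Proposition \ref{comparison} naturally in $\theta$ gives the displayed equivalence, and in particular shows that $\cP X(x,y)\in\cM$. The $E$-category structure and the preservation of products come from Lemmas \ref{replacement} and \ref{paths}.

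Finally, a family of paths $L\times[0,1]\to K$ yields the composite
\[
Z_\varnothing(L\times[0,1])\to L\times[0,1]\to K\to RK.
\]
This assignment commutes with concatenation and reparameterization.
\end{proof}

We now iterate $\cP$, in the way that path spaces are iterated in Construction \ref{trimble}.

\begin{const}
We define product-preserving functors $\dPi'_n\colon\cM\to\Tr'_n$ and natural maps $\kappa_n\colon\Pi'_nK\to\dPi'_ncK$ by induction on $n$.
\begin{itemize}[leftmargin=*]
\item We let $\dPi'_0X$ be the set of points of $X_0$, and $\kappa_0$ the identity.
\item We obtain $\dPi'_{n+1}X$ by applying $\dPi'_n$ to the homs of $\cP X$, and restricting the composition maps along the operad map $\kappa_n\colon\Pi'_nE\to\dPi'_ncE$. The map $\kappa_{n+1}$ is the identity on objects, and on homs it is the composite
\[
\Pi'_n(K(x,y))\to\dPi'_nc(K(x,y))\to\dPi'_n\big(\cP(cK)(x,y)\big).
\]
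It is a strict functor, by the naturality of $\kappa_n$ and Proposition \ref{unfold}.
\end{itemize}
These data commute with forgetting the top cells. In the limit they give a product-preserving functor $\dPi\colon\cM\to\Tr_\omega$ and a natural map $\kappa\colon\Pi_\omega\to\dPi c$, and we have
\[
(\dPi X)(x,y)=\dPi(\cP X(x,y)).
\]
\end{const}

\begin{proof}[Proof of Theorem \ref{main}]
We construct natural $h_n$-equivalences $w_n\colon\Sing X\to U_n\tau_n\dPi X$ for $X\in\cM$, by induction on $n$.

By Proposition \ref{unfold}, there is a $1$-cell from $x$ to $y$ in $\dPi X$ exactly when $(\Sing X)(x,y)$ is nonempty. So $\tau_0\dPi X=h_0\Sing X$, which defines $w_0$.

Suppose that $w_n$ is given. Then $U_n\tau_n\dPi$ preserves finite products and sends $c|\Delta^p|$ to a terminal object, so Construction \ref{descent} applies to it. The maps $\kappa\colon\Pi_\omega|\Delta^p|\to\dPi c|\Delta^p|$ induce an equivalence between the two functors on $\cD_S$ that define $(U_n)_!(\tau_{n+1}\dPi X)$ and $(U_n\tau_n\dPi)_!\cP X$. We thus have a natural zigzag
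\[
\Sing X\longleftarrow(\Sing X)|_S\simeq\Sing_!\cP X\xrightarrow{(w_n)_!}(U_n\tau_n\dPi)_!\cP X\simeq(U_n)_!(\tau_{n+1}\dPi X).
\]
Both arrows are $0$-surjective and are $h_n$-equivalences on homs. By Proposition \ref{truncation}(3), they are $h_{n+1}$-equivalences. Applying $h_{n+1}$ gives
\[
h_{n+1}\Sing X\simeq U_{n+1}\tau_{n+1}\dPi X,
\]
and this defines $w_{n+1}$.

Compatibility with truncation amounts to natural homotopies $t_nw_{n+1}\simeq w_n$. For $n=0$, both sides are maps to a set that agree on objects. The maps $t_{n+1}$, $w_{n+2}$ and $w_{n+1}$ are obtained from $t_n$, $w_{n+1}$ and $w_n$ by Construction \ref{descent}. Since that construction is natural in $u$, it turns the homotopy for $n$ into one for $n+1$.
\end{proof}

\begin{cor}\label{section}
Let $0\leq n\leq\omega$, and let $\mathcal W$ be the class of weak equivalences in $\Tr_n$. Then $U_n\colon\Tr_n[\mathcal W^{-1}]\to\Cat_n$ has a section.
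\end{cor}

\begin{proof}
Let $\tau_\omega$ be the identity. By Theorem \ref{main}, the functor $\tau_n\dPi$ sends levelwise weak equivalences to $\mathcal W$. So it induces a functor $\Seg\to\Tr_n[\mathcal W^{-1}]$. For finite $n$, its composite with $U_n$ is $h_n$, and we restrict it to $\Cat_n$. For $n=\omega$, the composite is $X\mapsto(h_mX)_m$. In this case we precompose with $\lim\colon\Cat_\omega\to\Seg$ and apply Lemma \ref{towers}.
\end{proof}

A category strictly enriched in $\Tr_n$ is a Trimble $(n+1)$-category, on which $\Pi_nE$ acts through the terminal operad.

\begin{cor}\label{enriched}
Let $n<\omega$. Every weak $(n+1)$-category is equivalent to $U_{n+1}A$ for a category $A$ strictly enriched in $\Tr_n$.
\end{cor}

\begin{proof}
Every $(\infty,n+1)$-category is presented by a category strictly enriched in fibrant $\Theta_n$-spaces \cite{BR,HaugsengRect}. By taking realizations and precomposing with the truncation $\Theta\to\Theta_n$, we may regard the latter as a category $C$ enriched in $\Seg^{\mathrm{top}}$. Let $A$ be obtained by applying the product-preserving functor $\tau_n\dPi$ to the homs of $C$. Then $w_n$ defines a map from the precategory of $C$ to $(U_n)_!A$, which is an $h_{n+1}$-equivalence by Proposition \ref{truncation}(3).
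\end{proof}

\subsection{Equivalences in the fundamental $\omega$-category}

The definition of $\omega$-equivalence in \cite[\textsection1.2]{HLOR} makes sense in a Trimble $\omega$-category, using the operations of Remark \ref{interchange}. A set $I$ of cells of positive dimension is an \emph{invertibility set} if, for each $a\colon x\to y$ in $I$, it contains cells $b\colon y\to x$, $b*a\to\id_x$ and $a*b\to\id_y$. An \emph{$\omega$-equivalence} is a member of some invertibility set.

The same definition applies to $X\in\Seg$, where cells are objects of iterated homs and $I$ is required to be closed under homotopy. We say that $X$ is \emph{coinductively complete} (cf.~\cite{ORW}) if the following holds when $Y$ is $X$ or any iterated hom of $X$: for all objects $x,y$, the space of paths from $x$ to $y$ in $Y_0$ maps by an equivalence onto the components of $Y(x,y)_0$ that consist of $\omega$-equivalences.

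From now on we leave $\Sing$ implicit. Given $X\in\cM$, each cell $a$ of $\dPi X$ of positive dimension is a $1$-cell $x\to y$ of $\dPi Y$, where $Y$ is obtained from $X$ by repeatedly taking homs of $\cP$. Through the equivalence $\cP Y(x,y)\simeq Y(x,y)$, it determines a homotopy class $[a]$ of $1$-cells of $Y$, and hence of cells of $X$.

\begin{prop}\label{equivalences}
A cell $a$ of $\dPi X$ is an $\omega$-equivalence if and only if $[a]$ is one.
\end{prop}

\begin{proof}
By Proposition \ref{unfold}, the assignment $a\mapsto[a]$ preserves identities and composites of $1$-cells of each $\dPi Y$, and it reaches every homotopy class of $1$-cells of $Y$ with given source and target. By the first property, the classes of the members of an invertibility set of $\dPi X$ form an invertibility set of $X$.

Conversely, let $I$ be the set of cells $a$ such that $[a]$ is an $\omega$-equivalence, and let $a\colon x\to y$ be a $1$-cell of $\dPi Y$ that lies in $I$. Represent a weak inverse of $[a]$ by a cell $b\colon y\to x$, which then lies in $I$. The objects $b*a$ and $\id_x$ of $Y'\coloneqq\cP Y(x,x)\simeq Y(x,x)$ are connected by an $\omega$-equivalence of $Y'$. This is represented by a $1$-cell $b*a\to\id_x$ of $\dPi Y'$, which lies in $I$. The same argument applies to $a*b$, so $I$ is an invertibility set.
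\end{proof}

Given a Trimble $\omega$-category $A$ and $d\geq0$, let $A_{\leq d}$ be the largest globular subset of $A$ whose cells of dimension greater than $d$ are all $\omega$-equivalences of $A$.

\begin{lem}
If $X\in\cM$ is coinductively complete, then $(\dPi X)_{\leq d}$ is closed under the operations of $\dPi X$.
\end{lem}

\begin{proof}
It suffices to show that the composition functors
\[
\Pi_\omega E(k)\times B(x_0,x_1)\times\dots\times B(x_{k-1},x_k)\to B(x_0,x_k)
\]
of each iterated hom $B$ produce $\omega$-equivalences when their inputs from $B$ are $\omega$-equivalences. On cells of positive dimension, this holds because strict functors and finite products preserve $\omega$-equivalences, and all such cells of $\Pi_\omega E(k)$ are $\omega$-equivalences. On objects, it follows from Propositions \ref{unfold} and \ref{equivalences}. Indeed, the $\omega$-equivalences of $X$ are the cells that come from paths, so they contain the identities and are closed under composition.
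\end{proof}

Given $X\in\cM$, its \emph{$d$-core} $X_{\leq d}\to X$ is obtained by precomposing $X$ with the truncation $\Theta\to\Theta_d\subseteq\Theta$. We have $X\simeq\colim_dX_{\leq d}$ in $\Seg$. If $X$ is coinductively complete, then $X_{\leq d}$ is its maximal sub-$(\infty,d)$-category.

\begin{thm}\label{coinductive}
Let $X\in\cM$ be coinductively complete. For each $d\geq0$, the map $\dPi(X_{\leq d})\to\dPi X$ induces a weak equivalence $\dPi(X_{\leq d})\to(\dPi X)_{\leq d}$. Consequently, there is a natural equivalence in $\Seg$
\[
X\simeq\colim_d\,\lim_n\,U_n\tau_n\big((\dPi X)_{\leq d}\big).
\]
\end{thm}

\begin{proof}
Call a map $f\colon Y\to X$ of $\cM$ a \emph{$d$-core inclusion} if $X$ is coinductively complete and $f$ identifies $Y$, up to equivalence, with the full subobject of $X_{\leq d}$ on a union of components of $X_0$. Let $A_f$ be the full subcategory of $(\dPi X)_{\leq d}$ on the points of these components.

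Consider the induced maps $f'\colon\cP Y(x,y)\to\cP X(fx,fy)$. If $d>0$, they are $(d-1)$-core inclusions, with all components selected. If $d=0$, they are $0$-core inclusions by coinductive completeness, with the components of the $\omega$-equivalences selected. In both cases $A_f(fx,fy)=A_{f'}$, using Proposition \ref{equivalences}. By induction on the dimension of cells, it follows that $\dPi f$ lands in $A_f$.

Every object of $A_f$ is joined by a path in $X_0$ to an object in the image of $f$. Through $\kappa$, such a path gives a strict functor $\Pi_\omega[0,1]\to A_f$. So the two objects are connected by $1$-cells in both directions. They also become equivalent in each $U_n\tau_nA_f$, since $U_n\Pi_n[0,1]$ is terminal.

We now prove that $U_n\tau_n$ inverts $\dPi Y\to A_f$, for all $d$ and all $d$-core inclusions, by induction on $n$. The previous paragraph, applied to $f'$, shows that $A_f(fx,fy)$ is nonempty only if $(\dPi Y)(x,y)$ is. Combined with the same paragraph for $f$, this shows that objects and zigzags of $1$-cells lift, which proves the case $n=0$. For the inductive step, the map $U_{n+1}\tau_{n+1}\dPi Y\to U_{n+1}\tau_{n+1}A_f$ is $0$-surjective by the previous paragraph, and it is an equivalence on homs by the inductive hypothesis for $f'$. So it is an equivalence, by Proposition \ref{truncation}(3).

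Taking $f$ to be $X_{\leq d}\to X$ proves the first assertion. Theorem \ref{main}, whose proof applies to all of $\cM$, then gives
\[
\lim_nU_n\tau_n\big((\dPi X)_{\leq d}\big)\simeq\lim_nh_n(X_{\leq d})\simeq X_{\leq d},
\]
naturally in $X$ and $d$. The second assertion follows by taking the colimit over $d$.
\end{proof}

\begin{thebibliography}{HLOR25}

\bibitem[BSP21]{BSP}
Clark Barwick and Christopher Schommer-Pries, \emph{On the unicity of the theory of higher categories}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[BR20]{BR}
Julia E. Bergner and Charles Rezk, \emph{Comparison of models for $(\infty,n)$-categories, I}, Geom. Topol. \textbf{17} (2013); \emph{II}, J. Topol. \textbf{13} (2020).

\bibitem[Cha26]{Chanavat}
Cl\'emence Chanavat, \emph{A strengthened $(\infty,n)$-categorical pasting theorem}, arXiv:2603.22242, 2026.

\bibitem[CH25]{CH}
Cl\'emence Chanavat and Amar Hadzihasanovic, \emph{Semi-strictification of $(\infty,n)$-categories}, arXiv:2507.00146, 2025.

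\bibitem[Che11]{Cheng}
Eugenia Cheng, \emph{Comparing operadic theories of $n$-category}, Homology Homotopy Appl. \textbf{13} (2011).

\bibitem[CC22]{CC}
Eugenia Cheng and Alexander S. Corner, \emph{Weak vertical composition}, preprint, 2022.

\bibitem[CL19]{CL}
Eugenia Cheng and Tom Leinster, \emph{Weak $\infty$-categories via terminal coalgebras}, Theory Appl. Categ. \textbf{34} (2019).

\bibitem[Dri04]{Drinfeld}
Vladimir Drinfeld, \emph{On the notion of geometric realization}, Mosc. Math. J. \textbf{4} (2004).

\bibitem[DS11]{DS}
Daniel Dugger and David I. Spivak, \emph{Rigidification of quasi-categories}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem[Dun88]{Dunn}
Gerald Dunn, \emph{Tensor product of operads and iterated loop spaces}, J. Pure Appl. Algebra \textbf{50} (1988).

\bibitem[GH15]{GH}
David Gepner and Rune Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. \textbf{279} (2015).

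\bibitem[GH26]{GepnerHeine}
David Gepner and Hadrian Heine, \emph{Homotopy posets, Postnikov towers, and hypercompletions of $\infty$-categories}, arXiv:2603.09903, 2026.

\bibitem[GPS95]{GPS}
Robert Gordon, A. John Power, and Ross Street, \emph{Coherence for tricategories}, Mem. Amer. Math. Soc. \textbf{117} (1995), no.~558.

\bibitem[HLOR25]{HLOR}
Amar Hadzihasanovic, F\'elix Loubaton, Viktoriya Ozornova, and Martina Rovelli, \emph{A model for the coherent walking $\omega$-equivalence}, Proc. Amer. Math. Soc. (2025).

\bibitem[Hau15]{HaugsengRect}
Rune Haugseng, \emph{Rectification of enriched $\infty$-categories}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[Hau18]{HaugsengTheta}
Rune Haugseng, \emph{On the equivalence between $\Theta_n$-spaces and iterated Segal spaces}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem[Hen18]{Henry}
Simon Henry, \emph{Regular polygraphs and the Simpson conjecture}, arXiv:1807.02627, 2018.

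\bibitem[JK07]{JK}
Andr\'e Joyal and Joachim Kock, \emph{Weak units and homotopy 3-types}, Contemp. Math., vol.~431, Amer. Math. Soc., 2007.

\bibitem[Lei02]{Leinster}
Tom Leinster, \emph{A survey of definitions of $n$-category}, Theory Appl. Categ. \textbf{10} (2002).

\bibitem[Lur09]{HTT}
Jacob Lurie, \emph{Higher topos theory}, Ann. of Math. Stud., vol.~170, Princeton University Press, 2009.

\bibitem[Lur17]{HA}
Jacob Lurie, \emph{Higher algebra}, available from the author's webpage, 2017.

\bibitem[Mar21]{Martini}
Louis Martini, \emph{Yoneda's lemma for internal higher categories}, arXiv:2103.17141, 2021.

\bibitem[May01]{May}
J. Peter May, \emph{Operadic categories, $A_\infty$-categories and $n$-categories}, notes of a talk, 2001.

\bibitem[Ope26]{OAI}
OpenAI, \emph{The Grothendieck homotopy hypothesis via elementary expansions}, preprint, github.com/openai/math, 2026.

\bibitem[ORW26]{ORW}
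Viktoriya Ozornova, Martina Rovelli, and Tashi Walde, \emph{Cores and localizations of $(\infty,\infty)$-categories}, arXiv:2603.11005, 2026.

\bibitem[Pao19]{Paoli}
Simona Paoli, \emph{Simplicial methods for higher categories}, Springer, 2019.

\bibitem[Rez10]{Rezk}
Charles Rezk, \emph{A Cartesian presentation of weak $n$-categories}, Geom. Topol. \textbf{14} (2010).

\bibitem[Seg73]{Segal}
Graeme Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. \textbf{21} (1973).

\bibitem[Sim98]{Simpson}
Carlos Simpson, \emph{Homotopy types of strict 3-groupoids}, arXiv:math/9810059, 1998.

\bibitem[Spa63]{Spanier}
Edwin Spanier, \emph{Quasi-topologies}, Duke Math. J. \textbf{30} (1963).

\bibitem[Zie20]{Ziemianski}
Krzysztof Ziemia\'nski, \emph{Spaces of directed paths on pre-cubical sets II}, J. Appl. Comput. Topol. \textbf{4} (2020).

\end{thebibliography}

\end{document}
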